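# Failure of strong cosmic censorship for the Einstein vacuum equations with negative cosmological constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strong cosmic censorship predicts that Cauchy horizons inside black holes become singular under generic perturbations of the initial data. We show that this prediction fails for the Einstein vacuum equations with negative cosmological constant in high dimensions. For every $m$, we find a static black hole with the following property. Every small smooth perturbation, evolved with fixed conformal boundary and without symmetry assumptions, converges exponentially to a nearby static black hole in the exterior, and it has a Cauchy horizon across which the metric extends with $C^m$ regularity. The proof adapts the large parameter damping mechanism in Hintz's work on constraint damping.

## 1. Introduction

We consider the Einstein vacuum equations with negative cosmological constant,
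$$\operatorname{Ric}(\mathbf g)+n\mathbf g=0,\tag{1.1}$$
for a Lorentzian metric $\mathbf g$ in dimension $n+1$. Let $(K,g_K)$ be a closed Riemannian manifold of dimension $n-1$ with $\operatorname{Ric}(g_K)=-(n-2)g_K$. Then (1.1) is solved by the *Kottler metrics* [Bir99]
$$\mathbf g_\epsilon=-F\,dt^2+F^{-1}dr^2+r^2g_K,\qquad F=r^2-1+\epsilon r^{2-n}.\tag{1.2}$$
For small $\epsilon>0$, the function $F$ has two positive zeros. The larger one is an event horizon, and the smaller one is a Cauchy horizon. At the timelike conformal boundary $r=\infty$ we impose the usual reflecting condition: the conformal class remains that of $-dt^2+g_K$.

**Theorem 1.1** (Stable Cauchy horizons in vacuum: rough form). *Let $m\in\mathbb N$. There exist $n$, $K$, and $\epsilon_0>0$ such that all smooth vacuum initial data which are sufficiently close to those of $\mathbf g_{\epsilon_0}$, and have the same conformal boundary, have a future development with the following properties.*

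1. (Nonlinear stability.) *In a neighborhood of the black hole exterior, the metric exists for all times. It converges exponentially fast to $\mathbf g_\epsilon$ for some $\epsilon$ close to $\epsilon_0$.*
2. (Extendibility.) *In the black hole interior, the development has a nonempty Cauchy horizon, across which it extends as a Lorentzian manifold with a $C^m$ metric.*

The precise statements are Theorems 4.1 and 5.3. Since the set of data is open, the $C^2$ formulation of strong cosmic censorship is false for (1.1), and so is Christodoulou's formulation in terms of locally square integrable Christoffel symbols [Chr09].

The theorem has the following limitations. The dimension is large and depends on $m$. The manifold $K$ is locally symmetric of high rank, so we obtain nothing for spherical conformal infinity or in $3+1$ dimensions. We do not claim that the extension is $C^\infty$, or that it solves (1.1) beyond the Cauchy horizon.

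### 1.1. Context and motivation

#### 1.1.1. Strong cosmic censorship

We refer to [VdM25] for a survey of Penrose's conjecture. For vanishing cosmological constant $\Lambda$, Dafermos–Luk [DL17] proved that the Kerr Cauchy horizon is stable in $C^0$. Recent work [Gur26, OAI26] addresses its generic instability at higher regularity.

When perturbations decay at an exponential rate $\gamma$, their regularity at a Cauchy horizon with surface gravity $\kappa_-$ is governed by $\gamma/\kappa_-$; see Hintz–Vasy [HV17] for linear waves. Dafermos [Daf14] conjectured that this leads to a vacuum counterexample near Kerr–de Sitter, but the linear analysis in [DERS18] indicates that it does not. Large values of $\gamma/\kappa_-$ were found in linear studies of charged de Sitter black holes [CCDHJ18, DRS18], and Dias–Reall–Santos [DRS19] found a violation for test fields on the three-dimensional BTZ black hole. The last work is the closest precursor of Theorem 1.1. For Kerr–AdS, Kehle [Keh22] proved a strong linear instability for Baire-generic parameters. We are not aware of an earlier counterexample without symmetry to the $C^2$ or Christodoulou formulation for the vacuum equations, for any $\Lambda$.

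#### 1.1.2. Stability for $\Lambda<0$

Local existence with prescribed conformal boundary is due to Friedrich [Fri95] and Enciso–Kamran [EK19]. With spherical conformal infinity, one expects instability. This is proved for anti-de Sitter space coupled to massless Vlasov matter [Mos23]. On Kerr–AdS, linear waves decay only logarithmically [HS14], and nonlinear waves on Schwarzschild–AdS can be weakly turbulent [KM26].

Nonlinear stability is known in symmetry classes [HS13, DW18]. For (1.2) with $\epsilon=0$, the quasinormal frequencies are known explicitly [BM06]. Theorem 1.1(1) appears to be the first nonlinear stability result for (1.1) with reflecting boundary conditions and no symmetry.

### 1.2. Elements of the proof

We use the following idea of Hintz [Hin26], which builds on [GMGCH05, HV18]. If a tensorial wave operator contains a sufficiently large timelike damping term, then one can prove decay directly on spacetime. Trapping and horizons do not obstruct this, and no mode analysis is needed. In [Hin26] the damping acts on violations of the gauge condition. Here we make it act on the metric perturbation itself, in two different ways.

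#### 1.2.1. Damping by commutation

The metric $r^{-2}\mathbf g_\epsilon$ is the product of a two-dimensional metric and $g_K$. In a suitable gauge, the linearized equations involve derivatives along $K$ only through the Laplacian. Property (T) provides manifolds $K$ on which this Laplacian is very large on the complement of the parallel tensors.

On this complement, we commute the equations with a radial operator of large order $k$. This produces a timelike damping term of size $k$, and the commutator errors are negligible when $n\gg k$. The resulting decay rate is as large as we wish, while $\kappa_-$ stays bounded as $n\to\infty$.

Commutations with a favorable sign are familiar from the red-shift effect [DR13, War15] and, at trapping, from [HK20, Mav23]. The length scale $n^{-1}$ near the horizon is that of the large dimension limit [EST13].

#### 1.2.2. Damping of the gauge

By a Birkhoff type argument, the part of the perturbation that is parallel along $K$ is pure gauge, up to a change of $\epsilon$ and quadratic terms. We add a term with a large parameter $\hbar^{-1}$ to the gauge condition, so that the gauge potential solves a strongly damped equation. This is the adjoint of the modification in [Hin26]. For damped gauges in other settings, see [LS09, Hin23].

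#### 1.2.3. Nonlinear analysis

Our decay estimates lose derivatives. We compensate for this with an energy estimate whose growth rate does not depend on the number of derivatives (cf. [Fan26]).

At the Cauchy horizon, the regularity $\gamma/\kappa_-$ is far below the Sobolev exponent $n/2$. We therefore straighten the horizon and use many tangential but few transversal derivatives, by means of Alinhac's good unknown [Ali89].

### 1.3. Outline

- In §2, we construct $K$ and the gauge-fixed operator.
- In §3, we prove the two damped estimates.
- In §4, we prove the nonlinear stability of the exterior.
- In §5, we treat the interior and complete the proof of Theorem 1.1.

## 2. Geometric setup and gauge fixing

In §§2–3, the constants $c,C$, and those implicit in $O(\cdot)$, are absolute. Subscripts indicate dependence on parameters, and $n$ is always large.

### 2.1. The cross section

Let $\ell$ be a multiple of $8$ and put $n=\ell(\ell+1)/2$, so that $4\mid n$. By [Bor63], $G=SL(\ell,\mathbb R)$ has a torsion-free cocompact lattice $\Gamma$. Set
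$$K=\Gamma\backslash G/SO(\ell).$$
Write $\mathfrak{sl}(\ell)=\mathfrak k\oplus\mathfrak p$ for the splitting into antisymmetric and symmetric matrices, with inner product $\operatorname{tr}(AB^T)$. The induced metric on $K$ has nonpositive sectional curvature and Einstein constant $-\ell$. We define $g_K$ to be $\ell/(n-2)$ times this metric.

Let $\Delta_K=\nabla_K^*\nabla_K$, and let $\Pi$ be the $L^2(K)$-orthogonal projection onto parallel tensors. Since $\mathfrak p$ is irreducible, there are no nonzero parallel 1-forms, and every parallel symmetric 2-tensor is a multiple of $g_K$.

**Lemma 2.1** (Spectral gap). *If $f$ is a tensor on $K$ of rank at most $2$ and $\Pi f=0$, then $\|\nabla_Kf\|^2\geq cn^{3/2}\|f\|^2$.*

*Proof.* Regard $f$ as an $SO(\ell)$-equivariant function $\Gamma\backslash G\to\mathfrak p^{\otimes j}$, $j\leq2$. It has mean zero. By Moore's theorem [Moo66], no nonzero mean zero function in $L^2(\Gamma\backslash G)$ is invariant under a closed noncompact subgroup of $G$.

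Property (T) for $SL(3,\mathbb R)$ [BHV08] provides $c_0>0$ such that $\sum_{i=1}^8\|Y_if\|^2\geq c_0\|f\|^2$ for all smooth vectors $f$ in every unitary representation without nonzero invariant vectors. Here $Y_i$ is an orthonormal basis of $\mathfrak{sl}(3)$, which we take to consist of five symmetric and three antisymmetric matrices.

Apply this to the $SO(\ell)$-conjugates of $SL(3,\mathbb R)\subset G$ and average. Since $\mathfrak p$ and $\mathfrak k$ are irreducible, we obtain
$$\frac5{\dim\mathfrak p}\sum_{Y\in\mathfrak p}\|Yf\|^2+\frac3{\dim\mathfrak k}\sum_{Y\in\mathfrak k}\|Yf\|^2\geq c_0\|f\|^2,$$
where the sums run over orthonormal bases. By equivariance, the second sum is bounded using the Casimir operator of $\mathfrak k$ on $(\mathbb R^\ell)^{\otimes2j}$, so it is at most $8(\ell-1)\|f\|^2$. For large $\ell$, the first sum is therefore at least $c\ell^2\|f\|^2$. Passing to $g_K$ multiplies it by $(n-2)/\ell$. ∎

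### 2.2. The conformal metric and function spaces

Let $z=r^{-1}$ and $\epsilon_0=\frac1{2n}$, and assume $n\epsilon\in[0.49,0.51]$. Put
$$V=1-z^2+\epsilon z^n,\qquad b=\sqrt{1-\epsilon z^{n-2}},\qquad\beta=zb=\sqrt{1-V}.$$
In terms of $T=t+\int_0^z\beta V^{-1}dz$ and $v=T-\int_0^z(1+\beta)^{-1}dz$, we have
$$g_\epsilon:=z^2\mathbf g_\epsilon=\hat g+g_K,\qquad\hat g=-dT^2+(dz-\beta\,dT)^2=-V\,dv^2-2\,dv\,dz.$$
As $n\to\infty$, we have $nV(e^{\rho/n})=-2\rho+n\epsilon e^\rho+o(1)$, locally uniformly with all derivatives. Hence the zeros of $V$ satisfy $1<z_+<z_1<z_-<e^{3/n}$, where $z_1:=e^{1/n}$. The hypersurface $z=z_1$ is spacelike and lies inside the black hole. Until §5 we work on
$$\Omega_{T_*}=[-1,T_*]_T\times(0,z_1]_z\times K,\qquad T_*\geq0.$$

Write $\theta=z\partial_z$. The vector fields
$$U=\partial_T+\beta\partial_z=\partial_T+b\theta,\qquad X=\partial_z$$
form an orthonormal frame for $\hat g$. They satisfy
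$$\nabla_UU=\nabla_UX=0,\quad\nabla_XU=[X,U]=\beta'X,\quad\nabla_XX=\beta'U,\quad\nabla z=X-\beta U.\tag{2.1}$$
Thus $\operatorname{div}U=\beta'$ and $\operatorname{div}X=0$. The operators $U,X,\theta,\partial_T$ act on tensors componentwise in this frame.

Set $\omega=z^{n-2}$ and $\varrho=1-e^{-4/n}z^2$. Since $\beta'=(1-\frac12n\epsilon\omega)/b$, the following bounds hold on $(0,z_1]$:
$$\begin{gathered}\tfrac14\leq\beta'\leq2,\qquad\tfrac34\leq b\leq1,\qquad|\theta^jb|\leq C_jn^{j-1}\omega\quad(j\geq1),\\ \varrho\geq n^{-1},\qquad|V-\varrho|\leq Cn^{-1},\qquad|1-\beta|\leq C\varrho,\qquad\varrho z^{n/2}\leq Cn^{-1}.\end{gathered}\tag{2.2}$$

Let $\partial_{\rm b}$ stand for any of $\partial_T,\theta,\nabla_K$. We use the norms
$$\|h\|_{s,\mu,\alpha}^2=\sum_{j\leq s}\int_{\Omega_{T_*}}e^{2\alpha T}z^{-2\mu}|\partial_{\rm b}^jh|^2\,dT\,\frac{dz}z\,dg_K.$$
For finite $T_*$, we write $h\in H^\mu$ if these norms are finite for all $s$. The two relevant weights are
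$$\mu_0=\tfrac n2-1,\qquad\mu_1=\tfrac{3n}4.$$
Sobolev embedding on unit cells in $(T,\log z)$ gives $|\partial_{\rm b}^jh|\leq C_{n,j,\mu,\alpha}e^{-\alpha T}z^\mu\|h\|_{j+n,\mu,\alpha}$.

### 2.3. The gauge-fixed operator

For $\mathbf g=z^{-2}g$, the left-hand side of (1.1) equals
$$E(g)=\operatorname{Ric}(g)+(n-1)z^{-1}\nabla_g^2z+\bigl(z^{-1}\Box_gz-nz^{-2}(|dz|_g^2-1)\bigr)g,\tag{2.3}$$
where $\Box_g=\operatorname{tr}_g\nabla_g^2$. For a vector field $\xi$ and a symmetric 2-tensor $h$, let
$$\mathcal D_g\xi=\mathcal L_\xi g-2z^{-1}\xi(z)g,\qquad\mathcal B_gh=\bigl(\operatorname{div}_gh-\tfrac12d\operatorname{tr}_gh-h(\Xi_g,\cdot)\bigr)^\sharp,$$
where $\Xi_g=(n-1)\nabla_g\log z$. Then $\mathcal D_g\xi=z^2\mathcal L_\xi\mathbf g$, and the second Bianchi identity for $\mathbf g$ reads $\mathcal B_gE(g)=0$. Commuting covariant derivatives gives
$$-\mathcal B_g\mathcal D_g\xi=-\Box_g\xi+\nabla_{\Xi_g}\xi-(\operatorname{Ric}(g)+\nabla\Xi_g)\xi-2(n-1)z^{-2}\xi(z)\nabla_gz.\tag{2.4}$$
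We omit the subscript when $g=g_\epsilon$. In that case,
$$\nabla^2z=\tfrac12V'\hat g,\qquad\operatorname{Ric}+\nabla\Xi=-(n-2)g_\epsilon-(n-1)z^{-2}dz^2.$$

Our basic gauge vector field, an analogue of the one in [Rin08], is
$$\Upsilon(g)^c=g^{ab}\bigl(\Gamma(g)-\Gamma(g_\epsilon)\bigr)^c_{ab}+\Xi_g^c-\Xi^c.$$
Its linearization at $g_\epsilon$ is $\mathcal B$. Put $P(g)=2E(g)-\mathcal D_g\Upsilon(g)$. To compute this, let $\Upsilon_0$ be the first term of $\Upsilon$, and insert
$$(n-1)z^{-1}\nabla_g^2z=\tfrac12\mathcal L_{\Xi_g}g+(n-1)z^{-2}dz^2,\qquad\Box_gz=\tfrac12V'\operatorname{tr}_g\hat g-\Upsilon_0(z)$$
into (2.3). The result is
$$\begin{aligned}P(g)={}&2\operatorname{Ric}(g)-\mathcal L_{\Upsilon_0}g+\mathcal L_\Xi g+2(n-1)z^{-2}dz^2\\&+\Bigl(2(n-2)+\frac{V'}z(\operatorname{tr}_g\hat g-2)-\frac2{z^2}(|dz|_g^2-V)\Bigr)g.\end{aligned}\tag{2.5}$$
The first two terms form the usual DeTurck operator. Its linearization is the Lichnerowicz operator $\Delta_L=-\Box+(\text{curvature})$. The linearization of $P$ at $g_\epsilon$ is thus
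$$Lh=\Delta_Lh+\mathcal L_\Xi h+2(n-2)h+\bigl(2z^{-2}h(\nabla z,\nabla z)-z^{-1}V'\operatorname{tr}_{\hat g}h\bigr)g_\epsilon.\tag{2.6}$$
Since $K$ is locally symmetric, the operators $L,\mathcal B,\mathcal D$ commute with $\Pi$.

We describe a symmetric 2-tensor by the three components
$$h(X,X),\qquad h(X,\cdot)|_{X^\perp},\qquad\bigl(h+\tfrac1{n-2}h(X,X)g_\epsilon\bigr)\big|_{X^\perp}.$$
Let $\mathsf N$ act on them by $2,1,0$, respectively. We declare the components to be orthogonal and measure them using $dT^2+g_K$. This fiber norm is equivalent to the standard one, uniformly in $n$. On vector fields, we let $\mathsf N=1$ on $\mathbb RX$ and $\mathsf N=0$ on $X^\perp$.

**Lemma 2.2** (Structure of the linear operators). *Both $L$ and $-\mathcal B\mathcal D$ are of the form*
$$U^2+(\beta'-(n-1)b)U+R_{\mathsf N}+\Delta_K+z^{-1}(A_1\theta+nA_0),\tag{2.7}$$
*where $R_{\mathsf N}=-z^{-2}(\theta-\mathsf N)(\theta-n+\mathsf N)$. The endomorphisms $A_i(z)$ are parallel along $K$ and satisfy $|\theta^jA_i|\leq C_j(1+n^j\omega)$ for $j\geq0$.*

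*Proof.* By (2.1), $\nabla_U=U$ and $\nabla_X=X+\beta'\mathsf J$, where $\mathsf J$ is constant and bounded. Hence
$$-\Box+\nabla_\Xi=U^2+(\beta'-(n-1)b)U-(X+\beta'\mathsf J)^2+\tfrac{n-1}z(X+\beta'\mathsf J)+\Delta_K.$$
The coefficient of $z^{-2}$ in (2.6) is
$$-2(n-1)\,dz\otimes_sh(\nabla z,\cdot)+2h(\nabla z,\nabla z)g_\epsilon.$$
If $\nabla z$ and $dz$ are replaced by $X$ and $X^\flat$, this acts on the three components by $2(2-n)$, $1-n$, $0$, that is, by $\mathsf N(\mathsf N-n)$. Together with $-X^2+\frac{n-1}zX$ it gives $R_{\mathsf N}$. The replacement changes the coefficient by $O(n\beta)$, which contributes to $A_0$.

All other terms contribute to $A_0,A_1$ by (2.2). For the curvature of $K$, note that its action on a symmetric tensor with eigenvalues $h_i$ has quadratic form bounded by $\sum|\sec_{ij}||h_ih_j|\leq(n-2)|h|^2$.

For $-\mathcal B\mathcal D=-\Box+\nabla_\Xi+(n-2)-(n-1)z^{-2}\nabla z\otimes dz$, the argument is the same. ∎

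For $k\in\mathbb N_0$, let $L_k$ be obtained from (2.7) by replacing $U$ with $U+k\beta'$ and $\mathsf N$ with $\mathsf N+k$. Let $\nu=\frac{n-1}2$. Conjugation by $z^\nu$ replaces $U$ with $U+\nu b$ and $\theta$ with $\theta+\nu$. Therefore,
$$\begin{aligned}z^{-\nu}L_kz^\nu\psi={}&(U^2+\beta'U-X^2+2k\beta'U+\Delta_K+\mathcal W_k)\psi\\&+O(|X\psi|+nz^{-1}|\psi|)+O_k\bigl((1+n\omega)|\psi|\bigr),\end{aligned}\tag{2.8}$$
with the symmetric potential
$$\mathcal W_k=z^{-2}\bigl((\tfrac n2-\mathsf N-k)^2-\tfrac14-\nu^2\beta^2\bigr)=z^{-2}\bigl(\nu^2V+O_k(n)\bigr).\tag{2.9}$$

## 3. Large parameter damping

In this section, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ include integration over $K$. For a vector field $J$ in the $(T,z)$-plane, $J(T)$ and $J(z)$ denote its components.

### 3.1. Damping by commutation

For $k\in\mathbb N$, define
$$\mathbf D=z^{-k}\prod_{i=0}^{k-1}(\theta-\mathsf N-2i),\qquad[h]=z^{-k}\sum_{j=0}^kn^j|\theta^{k-j}h|.$$

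**Lemma 3.1** (Commutation). *Let $n$ be large depending on $k$, and let $h\in H^{\mu_1}$. Then*
$$|\mathbf DLh-L_k\mathbf Dh|\leq C_k\bigl(z^{-1}(1+n\omega)[h]+\omega[\partial_Th]\bigr).\tag{3.1}$$
*Moreover, for every smooth non-increasing weight $w(z)>0$ such that $z^2w$ is bounded,*
$$\int_0^{z_1}w[h]^2z^{1-n}dz\leq C_k\int_0^{z_1}w|\mathbf Dh|^2z^{1-n}dz.\tag{3.2}$$

*Proof.* By acting on powers of $z$, one checks that $(X-z^{-1}\mathsf N)R_{\mathsf N}=R_{\mathsf N+1}(X-z^{-1}\mathsf N)$. The operator $\mathbf D$ is the composition of $X-z^{-1}(\mathsf N+i)$, $0\leq i<k$, with $i=0$ acting first. Thus $\mathbf DR_{\mathsf N}=R_{\mathsf N+k}\mathbf D$. Also, $\mathbf D$ commutes with $\Delta_K$.

Let $\mathsf R$ denote any operator $z^{-k}\sum_{j=1}^ka_j\theta^{k-j}$ with $|a_j|+n^{-1}|\theta a_j|\leq C_kn^j\omega$. Leibniz's rule, (2.2), and $\beta'=b+\theta b$ give
$$\mathbf DU=(U+k\beta')\mathbf D+\mathsf R,\qquad[\mathbf D,\beta'-(n-1)b]=\mathsf R.$$
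The errors arising from the first two terms of (2.7) are therefore of the form $U\mathsf Rh$, $\mathsf RUh$, and $O(n)\mathsf Rh$. They are bounded by $C_k\omega(n[h]+[\partial_Th])$. The commutator of $\mathbf D$ with the last term of (2.7) is bounded by $C_kz^{-1}(1+n\omega)[h]$, by the estimates for $A_i$. This proves (3.1).

For (3.2), write $\|\cdot\|$ for the norm of $L^2(wz^{1-n-2k}dz)$. Integration by parts gives
$$\int w\langle\theta f,f\rangle z^{1-n-2k}dz\geq(\tfrac n2+k-1)\|f\|^2,$$
since both $w'$ and the boundary term at $z_1$ have a favorable sign. Thus $n\|f\|+\|\theta f\|\leq C\|(\theta-\mathsf N-2i)f\|$ for $i<k$. Applying this $k$ times gives (3.2). ∎

**Proposition 3.2** (Decay on the kernel of $\Pi$). *For each $\alpha>0$ there exists $k$ such that the following holds for all sufficiently large $n$. If $h\in H^{\mu_1}$ vanishes for $T\leq0$ and $\Pi h=0$, then*
$$\|h\|_{0,\mu_0,\alpha}\leq C_{n,\alpha}\|Lh\|_{k,\mu_0+k,\alpha},$$
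*uniformly in $T_*$.*

*Proof.* We will choose a weight exponent $a\geq1$, then $k\geq a$, and finally $n$. Set
$$\psi=z^{-\nu}\mathbf Dh,\qquad p=(U+X)\psi,\qquad q=(U-X)\psi,$$
$$\mathsf e=\langle(\Delta_K+\mathcal W_k)\psi,\psi\rangle,\qquad\mathcal E=\varrho|p|^2+\varrho^{-1}|q|^2+\mathsf e,\qquad W=n^{3/2}+n^2\varrho z^{-2}.$$

• *The potential.* By (2.2) and (2.9), we have $\mathcal W_k\geq cn^2\varrho z^{-2}-C_kn$. Since $\Pi\psi=0$, Lemma 2.1 gives
$$\mathsf e\geq cW|\psi|^2,\qquad\text{while}\quad\varrho W\geq n^{1/2}.\tag{3.3}$$

• *The error terms.* By (2.1), $U^2+\beta'U-X^2=(U\mp X+\beta')(U\pm X)$. Define $F$ by
$$(U-X+\beta')p+k\beta'(p+q)+(\Delta_K+\mathcal W_k)\psi=F.\tag{3.4}$$
The first term also equals $(U+X+\beta')q$. We claim that
$$\int\varrho^{a+1}|F|^2dz\leq(C+C_kn^{-1/2})\int\varrho^a\mathcal E\,dz+C\int|\mathbf DLh|^2z^{1-n}dz.\tag{3.5}$$
Indeed, $F-z^{-\nu}\mathbf DLh$ is the sum of the errors in (2.8) and (3.1). For the first error in (2.8), we use $\varrho(|X\psi|^2+n^2z^{-2}|\psi|^2)\leq C\mathcal E$. For the others, (2.2) gives
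$$\varrho z^{-2}(1+n\omega)^2\leq C(\varrho z^{-2}+n)\leq Cn^{-1/2}W,\qquad\varrho\omega^2\leq Cn^{-1}.$$
Apply (3.2) to $h$ with $w=\varrho^aW$, and to $\partial_Th$ with $w=\varrho^a$. Since $2\partial_T\psi=(1-\beta)p+(1+\beta)q$, we have $|\partial_T\psi|^2\leq C\mathcal E$. This proves (3.5).

• *The energy current.* Let
$$J_+=|p|^2(U-X)+\mathsf e(U+X),\qquad J_-=|q|^2(U+X)+\mathsf e(U-X),$$
and $J_0=\langle p,\psi\rangle(U-X)$. Equation (3.4) gives
$$\begin{aligned}\operatorname{div}J_+&=2\langle F,p\rangle-2k\beta'\langle p,p+q\rangle+\beta'(\mathsf e-|p|^2)+(\beta+1)\langle\mathcal W_k'\psi,\psi\rangle,\\\operatorname{div}J_-&=2\langle F,q\rangle-2k\beta'\langle q,p+q\rangle+\beta'(\mathsf e-|q|^2)+(\beta-1)\langle\mathcal W_k'\psi,\psi\rangle,\\\operatorname{div}J_0&=\langle F,\psi\rangle+\langle p,q\rangle-\mathsf e-k\beta'\langle p+q,\psi\rangle.\end{aligned}$$
We use the current
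$$J=\varrho^a\bigl(\varrho J_++J_-+2k\beta'(1+\varrho)J_0\bigr).$$
The coefficient of $J_0$ is chosen so that the terms $\langle p,q\rangle$ cancel. The main terms in $-\varrho^{-a}\operatorname{div}J$ come from the damping and from differentiating $\varrho^a$. They are
$$\begin{aligned}&2k\beta'\bigl(\varrho|p|^2+|q|^2+(1+\varrho)\mathsf e\bigr)\\&\qquad+a\frac{|\varrho'|}\varrho\Bigl((1+\beta)(|q|^2+\varrho\mathsf e)-(1-\beta)(\varrho|p|^2+\mathsf e)\Bigr).\end{aligned}\tag{3.6}$$
We have $\beta'\geq\frac14$, $|1-\beta|\leq C\varrho$, and $\varrho+|\varrho'|\geq1$. Hence (3.6) is at least $a\mathcal E$, provided $k/a$ exceeds an absolute constant.

We bound the remaining terms as follows.

- Since $|\varrho(\beta+1)+\beta-1|\leq Cz\varrho$ and $|\mathcal W_k'|\leq Cn^2z^{-3}$, the terms with $\mathcal W_k'$ sum to $O(W|\psi|^2)=O(\mathcal E)$.
- The terms $\varrho'J_+(z)$, $\varrho\beta'(\mathsf e-|p|^2)$, and $\beta'(\mathsf e-|q|^2)$ are $O(\mathcal E)$.
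- The term $2\langle F,\varrho p+q\rangle$ is $O(\varrho|F|^2+\mathcal E)$.
- Since $(1-\beta)\beta''$ and $(1-\beta)\varrho'/\varrho$ are bounded, the other terms from $J_0$ are $O_k((|p|+|q|+|F|)|\psi|)$. By (3.3), this is at most $C_kn^{-1/4}(\mathcal E+\varrho|F|^2)$.

Integrate in $z$ and use (3.5). For $n$ large depending on $k$, we obtain
$$\frac d{dT}\int J(T)\,dz+J(z)\big|_{z=z_1}+(a-C)\int\varrho^a\mathcal E\,dz\leq C\int|\mathbf DLh|^2z^{1-n}dz,\tag{3.7}$$
where $C$ is absolute. There is no contribution from $z=0$, since $\psi$ and its $\partial_{\rm b}$-derivatives are bounded by multiples of $z^{n/4-k}$.

• *Conclusion.* By (3.3), $|\langle p,\psi\rangle|\leq Cn^{-1/4}(\varrho|p|^2+\mathsf e)$. Therefore,
$$\tfrac12\varrho^a\mathsf e\leq J(T)\leq3\varrho^a\mathcal E.$$
For the same reason, and since $\beta(z_1)>1$, the boundary term in (3.7) is nonnegative. Take $a=C+6\alpha+3$, multiply (3.7) by $e^{2\alpha T}$, and integrate in $T$. By (3.2) and (3.3), the integral $\int\varrho^a\mathcal E\,dz$ controls $\int|h|^2z^{1-n}dz$. This proves the proposition. ∎

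### 3.2. Damping of the gauge

A tensor in the range of $\Pi$ has the form $h=\hat h+\varphi g_K$, where $\hat h$ and $\varphi$ live on the $(T,z)$-plane. For $\hbar\in(0,1)$, define
$$\mathcal C_\hbar h=\hbar^{-1}\bigl(-\tfrac12\check h(U,U)U+\check h(U,X)X\bigr),\qquad\check h=\hat h-\varphi\hat g.$$
If $\xi=\xi^0U+\xi^1X$ is in the range of $\Pi$ and $h=\mathcal D\xi$, then $\check h=\mathcal L_\xi\hat g$. Hence, by (2.1),
$$\mathcal C_\hbar\mathcal D\xi=\hbar^{-1}\bigl((U\xi^0)U+(U\xi^1-\beta'\xi^1-X\xi^0)X\bigr).\tag{3.8}$$

**Proposition 3.3** (Decay of the gauge potential). *Let $\alpha>0$. For all sufficiently large $n$, there exists $\hbar>0$ such that the following holds. If $\xi=\Pi\xi\in H^{\mu_1}$ vanishes for $T\leq0$, then*
$$\|\mathcal D\xi\|_{0,\mu_0,\alpha}\leq C_{n,\alpha}\|(\mathcal C_\hbar-\mathcal B)\mathcal D\xi\|_{0,\mu_0,\alpha},$$
*uniformly in $T_*$.*

*Proof.* The off-diagonal term in (3.8) corresponds to the Jordan block discussed in [Hin26, §3]. We weaken it by rescaling: let $\psi=z^{-\nu}(\xi^0,\hbar^{1/2}\xi^1)$. Put
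$$\mathcal E=|U\psi|^2+|X\psi|^2+n^2z^{-2}|\psi|^2,\qquad f=z^{-\nu}(\mathcal C_\hbar-\mathcal B)\mathcal D\xi.$$
Equations (3.8) and (2.8), with $k=0$, give
$$(U^2+\beta'U-X^2+\mathcal W_0)\psi+\hbar^{-1}(U+\mathsf S)\psi=F,\qquad|F|\leq|f|+C\hbar^{-1/2}\mathcal E^{1/2}.$$
Here $\mathsf S=\operatorname{diag}(\nu b,\nu b-\beta')\geq n/3$ and $\mathcal W_0\geq\frac15n^2z^{-2}-n^2$.

We pair this equation with $2U\psi+\hbar^{-1}\psi$. The corresponding current is $J=J^0U+J^1X$, where
$$J^0=|U\psi|^2+|X\psi|^2+\langle\mathcal W_0\psi,\psi\rangle+\hbar^{-1}\langle\psi,U\psi\rangle+\tfrac12\hbar^{-2}|\psi|^2$$
and $J^1=-\langle X\psi,2U\psi+\hbar^{-1}\psi\rangle$. We find
$$\begin{aligned}\langle F,2U\psi+\hbar^{-1}\psi\rangle={}&\operatorname{div}J+\hbar^{-1}\bigl(|U\psi|^2+|X\psi|^2+\langle\mathcal W_0\psi,\psi\rangle\bigr)\\&+\hbar^{-2}\langle(\mathsf S-\tfrac12\beta')\psi,\psi\rangle+O_n(\mathcal E+\hbar^{-1}|\psi||U\psi|).\end{aligned}$$
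For small $\hbar$, the right-hand side is at least $\operatorname{div}J+\frac16\hbar^{-1}\mathcal E+\frac n4\hbar^{-2}|\psi|^2$. The left-hand side is at most
$$|f|^2+\tfrac1{12}\hbar^{-1}\mathcal E+C\hbar^{-2}|\psi|^2,$$
with $C$ absolute. Thus, for large $n$ and then small $\hbar$,
$$\operatorname{div}J+\tfrac1{12}\hbar^{-1}\mathcal E+\tfrac n5\hbar^{-2}|\psi|^2\leq|f|^2.$$

For small $\hbar$, we have $0\leq J(T)=J^0\leq C(\mathcal E+\hbar^{-2}|\psi|^2)$. Moreover,
$$J^0+J^1=|(U-X)\psi+\tfrac12\hbar^{-1}\psi|^2+\tfrac14\hbar^{-2}|\psi|^2+\langle\mathcal W_0\psi,\psi\rangle\geq0.$$
Hence the flux $J(z)=(\beta-1)J^0+(J^0+J^1)$ is nonnegative at $z_1$. Multiply by $e^{2\alpha T}$ and integrate, taking $n\gg\alpha$. Since $z^{-2\nu}|\mathcal D\xi|^2\leq C_{n,\hbar}\mathcal E$, this proves the claim. ∎

## 4. Nonlinear stability of the exterior

Smooth Cauchy data must satisfy the constraint equations and infinitely many compatibility conditions at the conformal boundary. We encode both by regarding initial data as solutions on the slab $\Omega_1$. The width of this slab plays no role in the proof.

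**Theorem 4.1** (Nonlinear stability with a prescribed decay rate). *Let $\gamma\geq1$. For all sufficiently large $\ell\in8\mathbb N$, there exist $s_0\in\mathbb N$ and $\delta>0$ such that the following holds. Let $g^{\rm in}$ solve $E(g^{\rm in})=0$ on $\Omega_1$, with*
$$g^{\rm in}-g_{\epsilon_0}\in H^{\mu_1},\qquad\|g^{\rm in}-g_{\epsilon_0}\|_{s_0,\mu_1,0}<\delta.$$
*Then there exist $\epsilon$ and a smooth solution of $E(g)=0$ on $\Omega_\infty$, equal to $g^{\rm in}$ for $T\leq0$, such that*
$$\|g-g_\epsilon\|_{s,\mu_1,\gamma}<\infty\quad\text{for all }s.$$
*Moreover, $|\epsilon-\epsilon_0|+\|g-g_\epsilon\|_{3n,\mu_1,\gamma}\leq C\|g^{\rm in}-g_{\epsilon_0}\|_{s_0,\mu_1,0}$.*

*Remark 4.2* (The class of data). In Fefferman–Graham coordinates, two vacuum metrics with the same boundary metric differ by $O(z^n)$. The weight $\mu_1=3n/4$ therefore imposes no condition on the free data at the boundary. Infinite-dimensional families of data, equal to Kottler data near $z=0$, are provided by localized gluing [CD03].

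We fix $\alpha=\frac32\gamma$, and then $k,n,\hbar$ according to Propositions 3.2 and 3.3, with $n\gg k$. In the rest of this section, constants may depend on these parameters, but not on $T_*$.

### 4.1. The parallel part and the mass

**Lemma 4.3** (Birkhoff's theorem with quadratic errors). *Let $h\in H^{\mu_1}$ satisfy $E(g_\epsilon+h)=0$, and suppose that $\mathcal Y:=\|h\|_{3n,\mu_1,\gamma}$ is small. Then, on $\Omega_{T_*}\cap\{v\geq-1\}$,*
$$\Pi h=\mathcal D\xi-\mathfrak m\,z^ndv^2+h'',\qquad|h''|+|\partial_{\rm b}h''|\leq C\mathcal Y^2z^{2\mu_1}e^{-2\gamma T}.\tag{4.1}$$
*Here $\xi=\Pi\xi\in H^{\mu_1+1}$ is given by (4.2) below, and $\mathfrak m=O(\mathcal Y)$ is a constant. The number $\epsilon+\mathfrak m$ depends only on the metric $g=g_\epsilon+h$.*

*Proof.* Use the coordinates $(v,z)$, and write $\Pi h=\hat h+\varphi g_K$. Define
$$\xi^z=-\tfrac12z\varphi,\qquad\xi^v=-\tfrac12\int_0^z\hat h_{zz}(v,z')\,dz'.\tag{4.2}$$
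The segment of integration lies in $\Omega_{T_*}$, and $T$ varies by at most $2$ along it. The tensor $h'=\Pi h-\mathcal D\xi$ has no $dz^2$ or $g_K$ component. It is thus tangent, at $(\mathcal V,\sigma)=(V,0)$, to the family of metrics
$$-e^{2\sigma}\mathcal V\,dv^2-2e^\sigma dv\,dz+g_K.$$
Denote the corresponding variations by $\dot{\mathcal V},\dot\sigma$.

Let $\dot E$ be the linearization of $E$ at $g_\epsilon$, applied to $h'$. This linearization annihilates $\mathcal D\xi$ and commutes with $\Pi$, and $E(g)=0$. Hence $z^2\dot E$ and its first two $\partial_{\rm b}$-derivatives are $O(\mathcal Y^2z^{2\mu_1}e^{-2\gamma T})$. By (2.3), the coefficients of $dz^2$ and $g_K$ in $z^2\dot E$ are
$$-(n-1)z\partial_z\dot\sigma\qquad\text{and}\qquad(z\partial_z-n)\dot{\mathcal V}+Vz\partial_z\dot\sigma.$$
Since $2\mu_1>n$, we can integrate from $z=0$. This gives (4.1), including the bound for two derivatives of $h''$, with a function $\mathfrak m(v)$ in place of the constant.

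The tensor $-\mathfrak m(v)z^ndv^2$ contributes $-\frac{n-1}2z^{n-1}\mathfrak m'(v)\,dv^2$ to $\dot E$. Since $2\mu_1-2>n-1$, we conclude that $\mathfrak m'=0$.

Finally, write the averaged metric $z^{-2}\Pi g$ as a warped product with radius function $r$. The limit of $r^{n-2}(|dr|^2+1-r^2)$ at $z=0$ is $\epsilon+\mathfrak m$. Indeed, the linearization of this expression annihilates $\mathcal D\xi$, and its quadratic terms are $O(z^{2\mu_1-n})$. ∎

We apply Lemma 4.3 to $g^{\rm in}$ and the reference metric $g_{\epsilon_0}$, and we set $\epsilon=\epsilon_0+\mathfrak m$. Relative to $g_\epsilon$, we then have $\mathfrak m=0$ for $g^{\rm in}$ and for every continuation of it. Write $h^{\rm in}=g^{\rm in}-g_\epsilon$ and $\mathsf d_s=\|h^{\rm in}\|_{s,\mu_1,0}$. Since $g_\epsilon-g_{\epsilon_0}=O(|\epsilon-\epsilon_0|z^{n-1})$, we have $\mathsf d_{s_0}\leq C\delta$ when $s_0\geq3n$.

### 4.2. High order estimates and local solvability

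Let $\chi(T)$ equal $1$ for $T\leq0$ and $0$ for $T\geq1$. Define
$$\varsigma=\chi\cdot\bigl(\Upsilon(g^{\rm in})-\mathcal C_\hbar\Pi h^{\rm in}\bigr),\qquad\tilde\Upsilon=\Upsilon(g)-\mathcal C_\hbar\Pi h-\varsigma,\qquad g=g_\epsilon+h.$$
We solve $2E(g)-\mathcal D_g\tilde\Upsilon=0$ with $h=h^{\rm in}$ for $T\leq0$. By (2.5), this equation reads
$$\mathbf Lh=Q(h)-\mathcal D_g\varsigma,\qquad\mathbf L=L+\mathcal D\mathcal C_\hbar\Pi.\tag{4.3}$$
Write $\mathcal Xh=(\nabla h,z^{-1}h)$. Then $Q(h)$ is the sum of $(g^{ab}-g_\epsilon^{ab})\nabla_a\nabla_bh$ and a quadratic form in $(\mathcal Xh,\mathcal X\Pi h)$ whose coefficients are smooth in $(z,h)$.

**Lemma 4.4** (A priori estimates). *There exist $\delta_0,\lambda>0$ such that the following holds. Suppose that $h\in H^{\mu_0}$ solves (4.3) and satisfies*
$$|\mathcal Xh|+|\partial_{\rm b}\mathcal Xh|\leq\delta_0e^{-T}.\tag{4.4}$$
*Then, for all $s\in\mathbb N_0$ and $\alpha'\in\mathbb R$,*
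$$\|h\|_{s,\mu_1,\alpha'}\leq C_{s,\alpha'}\bigl(\|h\|_{s+n,\mu_0,\alpha'}+\mathsf d_{s+n}\bigr),\tag{4.5}$$
$$\|h\|_{s,\mu_0,-\lambda}\leq C_s\mathsf d_{s+n}.\tag{4.6}$$

It is essential that $\lambda$ does not depend on $s$.

*Proof.* • *Improvement of the weight.* By (2.7), $z^2\mathbf L+(\theta-\mathsf N)(\theta-n+\mathsf N)$ is $z$ times an operator of order $2$ in $\partial_{\rm b}$. By (4.4) and the Moser inequalities,
$$\|z^2Q(h)\|_{s,\mu+1,\alpha'}\leq C\|h\|_{s+2,\mu,\alpha'}.$$
The eigenvalues of $\mathsf N$ are less than $\mu_0$, and those of $n-\mathsf N$ are greater than $\mu_1$. We can therefore integrate $\theta-\mathsf N$ from $z=0$ and $\theta-n+\mathsf N$ from $z_1$. This improves the weight from $\mu$ to $\mu+1\leq\mu_1$ at the cost of two derivatives. After $\frac n4+1$ steps we obtain (4.5). In particular, $h\in H^{\mu_1}$, so no boundary terms arise at $z=0$ below.

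• *The basic energy estimate.* Let $\mathscr A$ denote any linear combination of $\mathcal X$ and $\mathcal X\Pi$ with smooth stationary coefficients. Let
$$\mathbf L_g=\mathbf L-(g^{ab}-g_\epsilon^{ab})\nabla_a\nabla_b,\qquad\mathbf E[u]=\int|\mathcal Xu|^2z^{1-n}dz\,dg_K.$$
For $u=z^\nu\psi$, equations (2.8) and (4.4) give
$$z^{-\nu}\mathbf L_gu=-g^{ab}\nabla_a\nabla_b\psi+z^{-2}\bigl((\tfrac n2-\mathsf N)^2-\tfrac14\bigr)\psi+O(|\mathcal X\psi|+|\mathcal X\Pi\psi|).$$
The potential is positive, and $Uz=O(z)$. For small $\delta_0$, the hypersurface $z=z_1$ is a spacelike outflow boundary for $g$. The multiplier $U\psi$ therefore produces an energy $\mathbf E'[u]\sim\mathbf E[u]$ such that, for all $j\geq0$,
$$\frac d{dT}\mathbf E'[u]\leq\lambda_0\mathbf E'[u]+\int\bigl(|(\mathbf L_g+2j\beta'U)u|^2+C_j|u|^2\bigr)z^{1-n}dz\,dg_K.\tag{4.7}$$
The constant $\lambda_0$ is independent of $j$ because $\beta'>0$. It is also unchanged if $u$ carries additional indices along $K$.

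• *Commutation.* We have $(\theta+2)R_{\mathsf N}=R_{\mathsf N}\theta$ and $[\theta,U]=(\theta b)\theta$. Moreover, $U^2=bU\theta+U\partial_T+\mathscr A$. It follows that
$$(\theta+2)\mathbf L=(\mathbf L+2\beta'U)\theta+\mathscr A\partial_T+\mathscr A\nabla_K+\mathscr A.$$
Apply $(\theta+2)^j\partial_T^i\nabla_K^l$ to (4.3). This gives an equation for $(\mathbf L_g+2j\beta'U)\theta^j\partial_T^i\nabla_K^lh$. Its linear source terms are controlled by the energies of derivatives of $h$ which either have lower total order, or have the same total order and fewer factors $\theta$. The same holds for the term $C_j|u|^2$ in (4.7), which is absent for $j=0$.

This structure is triangular. Hence a linear combination $\mathbf E_s$ of the energies with $i+j+l\leq s$, with suitable positive coefficients, satisfies
$$\frac d{dT}\mathbf E_s\leq(\lambda_0+1)\mathbf E_s+\mathbf F_s.$$
Here $\mathbf F_s$ is the squared norm of the terms arising from $Q$ and $\varsigma$.

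The commutator with $(g^{ab}-g_\epsilon^{ab})\nabla_a\nabla_b$ consists of terms
$$\partial_{\rm b}^{j_1}\bigl(z^{-1}(g^{-1}-g_\epsilon^{-1})\bigr)\,\partial_{\rm b}^{j_2}\mathcal Xh,\qquad j_1,j_2\leq s,\quad j_1+j_2\leq s+1.$$
The Moser inequalities and (4.4) therefore give
$$\int_{T-1}^T\mathbf F_s\leq C_se^{-T}\Bigl(\mathsf d_{s+n}^2+\int_{T-1}^T\mathbf E_s\Bigr),\qquad0\leq T\leq T_*.$$
Grönwall's inequality yields $\mathbf E_s(T)\leq C_se^{(\lambda_0+1)T}\mathsf d_{s+n}^2$. This proves (4.6) with $\lambda=\lambda_0+1$. ∎

**Lemma 4.5** (Local solvability and propagation of the gauge condition). *Let $h\in H^{\mu_0}$ solve (4.3) on $\Omega_{T_*}$, and suppose that (4.4) holds with $\delta_0/2$ in place of $\delta_0$. Then $\tilde\Upsilon=0$ and $E(g)=0$. Moreover, $h$ extends as a solution of class $H^{\mu_1}$ to a larger time interval.*

*Proof.* The Bianchi identity gives $\mathcal B_g\mathcal D_g\tilde\Upsilon=0$. By (2.4) and Lemma 2.2, the basic energy estimate in the previous proof applies to this equation. Since $\tilde\Upsilon\in H^{\mu_1-1}$ vanishes for $T\leq0$, it vanishes identically. Hence so does $E(g)$.

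To extend the solution, let $\bar h\in H^{\mu_1}$ be any extension of $h$. We seek a solution $\bar h+u$ with $u=0$ for $T\leq T_*$. Writing $\tilde Q$ for the right-hand side of (4.3), we need to solve
$$\mathbf Lu=\tilde Q(\bar h+u)-\tilde Q(\bar h)+f,$$
where $f\in H^{\mu_1-2}$ vanishes for $T\leq T_*$. We first multiply $\tilde Q(\bar h+u)-\tilde Q(\bar h)$ by $\chi_0(z/\eta)$, where $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$.

Away from $z=0$, this is a regular quasilinear wave system. In $z<\eta$ it is linear and stationary. In the coordinates $(t,z)$, the operator acting on $z^{-\nu}u$ there is
$$V^{-1}\partial_t^2-\partial_zV\partial_z+\Delta_K+\mathcal W_0+\mathscr A.$$
The forward problem for this operator on $(0,\frac12)\times K$ is solved using the Friedrichs extension and Duhamel's formula, because $\mathscr A$ is bounded from the energy space to $L^2$. Commutation with $\partial_t$ and $\Delta_K$ gives tangential regularity. The equation then gives regularity under $\theta$, and the proof of (4.5) gives the weight $\mu_1$.

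By finite speed of propagation in $z$, the two local theories can be patched together. The estimates in the proof of Lemma 4.4 apply uniformly in $\eta$, since all $\theta$-derivatives of $\chi_0(z/\eta)$ are uniformly bounded. The solutions therefore exist on a common time interval, and a subsequence converges to the desired solution as $\eta\to0$. ∎

### 4.3. Combination; proof of Theorem 4.1

Let $h\in H^{\mu_1}$ solve (4.3) on $\Omega_{T_*}$. Suppose that $\mathcal Y=\|h\|_{3n,\mu_1,\gamma}$ is so small that Lemmas 4.3–4.5 apply. For $T\geq1$, we have $\varsigma=0$ and $v\geq-1$. Thus
$$L(1-\Pi)h=(1-\Pi)Q(h),\qquad\|Q(h)\|_{k,\mu_0+k,\alpha}\leq C\mathcal Y^2,$$
where the estimate follows from Sobolev embedding and $\alpha<2\gamma$.

Next, apply $\Pi$ to the gauge condition $\Upsilon(g)=\mathcal C_\hbar\Pi h$, and insert (4.1) with $\mathfrak m=0$. For $T\geq1$, this gives
$$(\mathcal C_\hbar-\mathcal B)\mathcal D\xi=\Pi(\Upsilon(g)-\mathcal Bh)-(\mathcal C_\hbar-\mathcal B)h''=O(\mathcal Y^2z^{2\mu_1-1}e^{-2\gamma T}).$$

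Let $\chi_1(T)=1-\chi(T-1)$. Apply Proposition 3.2 to $\chi_1(1-\Pi)h$ and Proposition 3.3 to $\chi_1\xi$. The terms supported in $T\leq2$ are bounded by the data, by (4.2), (4.5), and (4.6). We obtain
$$\|h\|_{0,\mu_0,\alpha}\leq C(\mathsf d_{4n}+\mathcal Y^2).\tag{4.8}$$

Given $s$, choose $s'$ so large that $(1-\frac s{s'})\alpha-\frac s{s'}\lambda\geq\gamma$. This is possible because $\lambda$ does not depend on $s'$. Interpolation gives
$$\|h\|_{s,\mu_0,\gamma}\leq C_s\bigl(\|h\|_{0,\mu_0,\alpha}+\|h\|_{s',\mu_0,-\lambda}\bigr).\tag{4.9}$$
Take $s=4n$ and combine (4.5), (4.6), (4.8), and (4.9). For a suitable $s_0$, this yields
$$\mathcal Y\leq C(\mathsf d_{s_0}+\mathcal Y^2).$$

The quantity $\mathcal Y$ depends continuously on $T_*$. For small $\delta$, it therefore remains bounded by $2C\mathsf d_{s_0}$ as long as the solution exists. By (4.6), all higher norms remain finite on bounded time intervals. Lemma 4.5 now gives global existence. Finally, (4.9) for general $s$, together with (4.5), gives the decay of all derivatives. ∎

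## 5. The Cauchy horizon

### 5.1. Estimates in the black hole interior

Introduce
$$x=n(z_--z),\qquad x_1=n(z_--z_1),\qquad f(x)=-nV.$$
Then $f(0)=0$, and $f>0$ on $(0,x_1]$. The number $x_1$, and each derivative of $f$ on $[-1,x_1]$, are bounded uniformly in $n$. In terms of $u=-v+2\int_x^{x_1}f^{-1}dx$, we have
$$ng_\epsilon=f\,du^2+2\,du\,dx+ng_K.$$
This is smooth across the Cauchy horizon $x=0$, where $v=+\infty$.

The vector fields
$$Y=-\partial_x,\qquad Z=\partial_u-\tfrac12f\partial_x$$
are future null. They satisfy $Zv=0$ and $[Z,Y]=\frac12f'Y$. We use the time function $\tau=u-x$. On $x=x_1$, the limit $T\to+\infty$ corresponds to $\tau\to-\infty$.

We now take components in the frame $Y,Z$, which we declare to be orthonormal, and we use $ng_K$ along $K$. By (2.6) and the curvature bound in the proof of Lemma 2.2,
$$n^{-1}L=2YZ+n^{-1}\Delta_K+B_1Y+B_2Z+B_0.\tag{5.1}$$
The endomorphisms $B_i(x)$ are parallel along $K$. They and their derivatives are bounded *uniformly in $n$*.

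**Proposition 5.1** (Regularity up to the Cauchy horizon). *For each $m\geq3$ there exists $\gamma_m$, independent of $n$, with the following property. Let $g$ be given by Theorem 4.1 with $\gamma>\gamma_m$. Then there exist $\tau_0$ and a smooth solution $\mathbf g$ of (1.1) on*
$$\mathcal R=\{0<x\leq x_1,\ \tau\leq\tau_0\}\times K$$
*which induces the same first and second fundamental forms on $x=x_1$ as $z^{-2}g$. The level sets of $v$ are null for $\mathbf g$. In the coordinates $(u,x)$, all derivatives of $\mathbf g-\mathbf g_\epsilon$ of order at most $m-1$ are $O(e^{\gamma\tau})$.*

*Proof.* Constants may depend on $n$ and on $g$, except for $C_m$, which depends only on $m$.

• *The equations.* On $x=x_1$, we modify $\partial_xg$ by a term $dx\otimes_s\zeta$ so that $\Upsilon(g)=0$ there. This does not change the fundamental forms. The Cauchy data of $h=g-g_\epsilon$ are then $O(e^{\gamma\tau})$ with all derivatives. We solve $P(g)=0$ with these data. By the constraint equations and the Bianchi identity, $\Upsilon(g)=0$ and $E(g)=0$ in their domain of dependence.

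We seek a map $\Psi(u,x,y)=(u,x+\phi(u,x,y),y)$, $y\in K$, with $\phi=0$ at $x=x_1$, such that $dv$ is null for $\tilde g=\Psi^*(ng)$. Let $\tilde h$ be obtained by composing the components of $h$ with $\Psi$. The image of a level set of $v$ has conormal $dx-(Z\phi-\frac12f)du-d_K\phi$. The requirement that it be null can be solved for $Z\phi$:
$$Z\phi=H(x,\phi,\nabla_K\phi,\tilde h)=-\tfrac12f'\phi+B_3\tilde h+(\text{quadratic terms}).\tag{5.2}$$

Write $\Phi=(\tilde h,\phi)$, and let $\partial$ stand for $\partial_u,\partial_x,\nabla_K$. By the chain rule, $P(g)=0$ becomes
$$\tilde g^{ab}(\partial_a\partial_b\tilde h-\eta\,\partial_a\partial_b\phi)=\tilde F(x,\Phi,\partial\Phi),\qquad\eta=\frac{\partial_x\tilde h}{1+\partial_x\phi}.\tag{5.3}$$
Here $\tilde F$ and $\tilde g^{ab}$ are smooth functions of $(x,\Phi,\partial\Phi)$. The linearization of (5.3) at $\Phi=0$ is $n^{-1}L\tilde h=0$. Since $dv$ is null, *the operator $\tilde g^{ab}\partial_a\partial_b$, written in terms of $Y,Z,\nabla_K$, has no $Y^2$ term.*

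The hypersurface $x=x_1$ is noncharacteristic for (5.2) and (5.3). Hence all derivatives of $\Phi$ are $O(e^{\gamma\tau})$ there.

We work on the compact sets $\mathcal R\cap\{v\leq v_*\}$. There the standard local theory for wave equations and eikonal equations applies: a smooth solution exists up to any value of $\tau$ for which $\|\Phi\|_{C^3}$ stays small. It thus suffices to prove bounds that are uniform in $v_*$.

Let $s=2n+2m+8$. For $I=(i,j,l)$, write $D^I=Y^jZ^i\nabla_K^l$, and set
$$\mathcal N(\tau)^2=\sum_{|I|\leq s+1,\ j\leq m+1}\|D^I\Phi\|_{L^2}^2.$$
The norms are taken on the level set of $\tau$ inside $\{v\leq v_*\}$. Sobolev embedding on $K$, and integration along this level set from $x=x_1$, give
$$\sup\sum_{|I|\leq m}|D^I\Phi|\leq C(\mathcal N+e^{\gamma\tau}).\tag{5.4}$$
As a bootstrap assumption, we suppose that $\mathcal N+e^{\gamma\tau}$ is small.

• *Products.* Consider a product of two or more factors $D^{I_r}\Phi$, with a coefficient that is smooth in $(x,\Phi,\partial\Phi)$. Call it *admissible* if every factor appears in $\mathcal N$ and
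$$\sum_r(|I_r|-1)_+\leq s+1,\qquad\sum_r(j_r-1)_+\leq m.$$
At most one factor has $|I_r|=s+1$ or $j_r=m+1$. We estimate this factor (or any one factor, if there is none) in $L^2$ with respect to $x$, and the others in $L^\infty$. At most one factor has $|I_r|>\frac s2+2$. We estimate a factor of highest order in $L^2(K)$, and the others in $L^\infty(K)$. Thus admissible products are bounded in $L^2$ by $C(\mathcal N+e^{\gamma\tau})\mathcal N$. We call any term with this bound *quadratic*.

• *Commutation.* For $|I|\leq s$ and $j\leq m$, apply $Y^j(Z-\frac12f')^i\nabla_K^l$ to (5.3). The terms with $|I|+2$ derivatives combine to the wave operator applied to the good unknown
$$G_I=D^I\tilde h-\eta D^I\phi,$$
up to the terms $\partial\eta\,\partial D^I\phi$ and $\partial^2\eta\,D^I\phi$. These two terms are quadratic by (5.4). All other nonlinear terms are admissible, since no factor in (5.3) carries more than one $Y$-derivative.

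For the linear terms, we use (5.1) and the identities
$$(Z-\tfrac12f')YZ=YZ^2,\qquad Y^jYZ=YZY^j-\tfrac j2f'Y^{j+1}+(\text{terms of order}\leq j).$$
We obtain
$$\tilde g^{ab}\partial_a\partial_bG_I=F_I+F_I'+(\text{quadratic}),\qquad|F_I|\leq C_m(|\partial G_I|+|G_I|).\tag{5.5}$$
Here $F_I'$ is linear in $D^{I'}\tilde h$ and $\partial D^{I'}\tilde h$, where $j'\leq j$ and either $|I'|<|I|$, or $|I'|=|I|$ and $i'<i$. The latter case arises from the term $\Delta_K$ in (5.1).

Similarly, for $|I|\leq s+1$ and $j\leq m+1$, equation (5.2) gives
$$\Bigl(Z-\frac{\partial H}{\partial(\nabla_K\phi)}\cdot\nabla_K\Bigr)D^I\phi=\tfrac{j-1}2f'D^I\phi+F_I''+(\text{quadratic}).\tag{5.6}$$
Here $F_I''$ is linear in lower order derivatives of $\phi$ and in derivatives of $\tilde h$, all of which appear in $\mathcal N$.

• *The energy estimate.* Use the multiplier $(Y+Z)G_I$ in (5.5) and $D^I\phi$ in (5.6). Control $G_I$ itself by integration along $Z$. The hypersurface $v=v_*$ is null, so the wave energy flux through it is nonnegative. The transport vector fields are tangent to it. The flux through $x=x_1$ is $O(e^{2\gamma\tau})$.

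The terms $F_I',F_I''$ are strictly triangular if we order the unknowns $G_I$ by $(|I|,i)$ and place the derivatives of $\phi$ after them. Therefore, a suitable linear combination $\mathbf E\sim\mathcal N^2$ of the energies satisfies
$$\frac{d\mathbf E}{d\tau}\leq\bigl(2\gamma_m+C\mathbf E^{1/2}+Ce^{\gamma\tau}\bigr)\mathbf E+Ce^{2\gamma\tau}.$$
The constant $\gamma_m$ is determined by $C_m$ and the bounds for $f$, so it is independent of $n$.

At the smallest value of $\tau$ on $\mathcal R\cap\{v\leq v_*\}$, we have $\mathbf E=0$. Since $\gamma>\gamma_m$, we conclude that $\mathbf E\leq Ce^{2\gamma\tau}$ for $\tau\leq\tau_0$, where $C$ and $\tau_0$ are independent of $v_*$. For sufficiently negative $\tau_0$, this improves the bootstrap assumption. By (5.4), the metric $\mathbf g=\Psi^*(z^{-2}g)$ has the stated properties. ∎

### 5.2. Extendibility

**Definition 5.2** (Future development). A *future development* is a smooth solution of (1.1) to the future of a spacelike initial hypersurface, with the following two properties. First, it has a conformal completion whose boundary consists of copies of $[-1,\infty)\times K$ with the conformal class of $-dT^2+g_K$. Second, the causal past of every point has compact closure in this completion.

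The second property is the compactness part of global hyperbolicity for spacetimes with timelike boundary. We allow the initial hypersurface to continue beyond $z=z_1$, for instance to a second asymptotic end.

**Theorem 5.3** (Stable Cauchy horizons in vacuum: precise form). *Let $m\in\mathbb N$. For all sufficiently large $\ell\in8\mathbb N$, there exist $s_0$ and $\delta$ such that every $g^{\rm in}$ as in Theorem 4.1 has a future development $(M,\mathbf g)$ with the following properties.*

1. *$M$ contains the region $z<z_1$ of the solution in Theorem 4.1.*
2. *Every future development $\hat M\supset M$, and in particular every maximal one, is isometric to a proper open subset of a connected Lorentzian manifold with a $C^m$ metric.*

*Proof.* Fix $\gamma>\max(1,\gamma_{m+2})$, and then apply Theorem 4.1. This order of choices is possible because $\gamma_{m+2}$ is independent of $n$.

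Glue the region $\mathcal R\cap\{\tau<\tau_0\}$ from Proposition 5.1 to $\Omega_\infty\cap\{z<z_1\}$ along $x=x_1$. The two metrics induce the same data on this spacelike hypersurface. By local uniqueness for the Einstein equations, the result is a smooth solution $M$. Past-directed causal curves in $\mathcal R$ do not increase $v$ or $\tau$, so they stay in a compact set until they reach $x=x_1$. Hence $M$ is a future development.

By Proposition 5.1, the metric on $\mathcal R$ has bounded derivatives up to order $m+1$. It is therefore $C^m$ up to $x=0$, and it is close to $\mathbf g_\epsilon$ there. For small $\delta'>0$, it extends as a $C^m$ Lorentzian metric to
$$\mathcal U=\{-\delta'<x<x_1,\ \tau_0-1<\tau<\tau_0\}\times K.$$
Attach $\mathcal U$ to $\hat M$ along $\mathcal U\cap\{x>0\}$. It remains to show that the result is Hausdorff.

Suppose it is not. Then there is a sequence $p_j\in\mathcal U\cap\{x>0\}$ which converges in $\mathcal U$ to a point with $x=0$, and in $\hat M$ to a point $p$. In particular, $v(p_j)\to\infty$.

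Follow the null generator of the level set of $v$ through $p_j$ to the past, until it meets $z=z_1$. Then continue along the past timelike vector field $-U-\frac12X$. This curve reaches the conformal boundary at a time $T_j\geq v(p_j)-4$.

Let $p'\in\hat M$ lie in the chronological future of $p$. For large $j$, all of these curves lie in the causal past of $p'$. Since $T_j\to\infty$, the closure of this causal past is not compact. This contradicts Definition 5.2. ∎

The last argument shows that no future development containing $M$ can reach $x=0$, so this hypersurface is a Cauchy horizon. This completes the proof of Theorem 1.1.
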